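\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PG}{\mathrm{PG}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{$L^p$ averages and the deep holes of Reed--Solomon codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Whether a normal rational curve over $\mathbb{F}_q$ can be enlarged to a bigger arc is a classical question in finite geometry. It is equivalent to finding the covering radius of a projective Reed--Solomon code. We answer it for all sufficiently large $q$: for $2\leq N\leq q-2$ the curve in $\PG(N,q)$ is complete, apart from the two known exceptions in characteristic two. We also prove the Cheng--Murray conjecture on deep holes for all sufficiently large odd $q$, and for large even $q$ when the dimension is at least $4$ and different from $q-3$. The main new ingredient is a structure theorem for codes of dimension at least $q^\eps$ and redundancy not too small, which describes the words whose distance from the code is close to the maximum. We obtain it by estimating $L^p$ averages of the Fourier transform of a set of split polynomials.
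\end{abstract}

\tableofcontents

\section{Introduction}

Many questions in coding theory and finite geometry ask whether some equations over a finite field have a solution with distinct coordinates. If the equations have small degree, then Weil's theorem controls all the relevant Fourier coefficients and the solutions can be counted, see e.g.~\cite{liwan,wan}. The questions studied here involve an \emph{arbitrary} function on $\Fq$. Its degree is typically close to $q$, and then Weil's bound says nothing.

Fraser \cite{fraser} proposed studying subsets of $\Fq^d$ through the $L^p$ averages of their Fourier transforms, with the zero frequency removed and with $p$ left free to suit the application. He showed that these averages can be small for sets with poor uniform Fourier decay, and that random sets have very good averages for each finite $p$. We apply this idea to the set of polynomials whose roots lie in a small random subset of $\Fq$. We remove all frequencies of low rank from the average, and treat them separately. The average over the remaining frequencies is small enough to handle every received word at once.

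Our main application is to the completeness of normal rational curves, which is the basic special case of Segre's problem on the largest size of an arc \cite{segre}. To the best of our knowledge, it was open in a range of dimensions whenever $q$ is a large square or a large power of a fixed prime. We settle it for all sufficiently large $q$ (Theorem \ref{nrc}), together with the deep hole conjecture of Cheng and Murray \cite{cm} (Theorem \ref{cmthm}). These results use known theorems for codes of very small dimension or bounded redundancy. We have not computed how large $q$ must be.

The paper is organised as follows. Section \ref{framework} translates the problem into one about split forms. Section \ref{randomsec} contains the $L^p$ estimate (Theorem \ref{lp}). In Section \ref{farsec} we deduce the structure theorem (Theorem \ref{main} and Corollary \ref{exact}). Section \ref{applications} contains the applications and compares them with earlier work. These include a classification of the deep holes of projective Reed--Solomon codes (Theorem \ref{prs}).

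Our strategy has a precursor in the work of Storme \cite{storme}. He projected the curve onto a conic and used the small saturating subsets of conics found by Kov\'acs \cite{kovacs}. Our splitting sets are higher dimensional versions of these, and can be much smaller than $\sqrt q$.

\subsection{Background:~Reed--Solomon codes and Fourier transforms}

Let $V_i$ be the space of binary forms of degree $i$ in $X,Z$ over $\Fq$, with $V_{-1}=\{0\}$. Write $\PP=\Fq\cup\{\infty\}$. We evaluate forms at $x\in\Fq$ using the vector $(x,1)$, and at $\infty$ using $(1,0)$. Put $\ell_x=X-xZ$ and $\ell_\infty=Z$. For a set or tuple $S$ of points, let
\[
f_S=\prod_{x\in S}\ell_x .
\]
For $D\subseteq\PP$ with $\#D=n>k\geq1$, the \emph{Reed--Solomon code} $C_k(D)$ consists of the restrictions to $D$ of the forms in $V_{k-1}$. It is called \emph{standard} if $D=\Fq$ and \emph{projective} if $D=\PP$. Its \emph{redundancy} is $n-k$.

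A \emph{word} is a function $u:D\to\Fq$, and $\dist(u)$ denotes its Hamming distance from $C_k(D)$. Interpolation gives $\dist(u)\leq n-k$. The largest value of $\dist(u)$ is the \emph{covering radius}, and the words attaining it are the \emph{deep holes}.

The \emph{rank} of $u$ is the least $\rho\geq 0$ for which the Welch--Berlekamp equation
\begin{equation}\label{key}
Qu=P \ \text{ on } D,\qquad 0\neq Q\in V_\rho,\quad P\in V_{k-1+\rho},
\end{equation}
has a solution. Taking $Q=f_E$, where $E$ is the set on which $u$ differs from a nearest codeword, shows that
\begin{equation}\label{rankdist}
\rk u\leq\dist(u).
\end{equation}

Fix a non-trivial additive character $\chi$ of $\Fq$. The Fourier transform of a random element $f$ of $V_i$ is the function $\mu\mapsto\EE\,\chi(\mu(f))$ on the dual space $V_i^*$.

\section{An $L^p$ approach to split forms}\label{framework}

Let $\lambda\in V_N^*$ and $0\leq e\leq N+1$. A form $Q\in V_e$ \emph{annihilates} $\lambda$ if $\lambda(QF)=0$ for all $F\in V_{N-e}$. The \emph{rank} of $\lambda$ is the least degree of a non-zero annihilator. Multiples of annihilators are annihilators. Moreover, if $g$ is a non-zero form of degree at most $N$, then the functional $\lambda_g(F)=\lambda(gF)$ satisfies
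\begin{equation}\label{drop}
\rk\lambda_g\geq\rk\lambda-\deg g,
\end{equation}
because $gQ$ annihilates $\lambda$ whenever $Q$ annihilates $\lambda_g$.

Our key definition is the following. A set $A\subseteq\Fq$ is \emph{$(j,c)$-splitting} if every $\lambda\in V_{j+c-1}^*$ of rank greater than $c$ is annihilated by $f_S$ for some $S\subseteq A$ with $\#S=j$.

To find such sets, take lists $A_1,\dots,A_j$ of $m$ elements of $\Fq$ each, and consider
\begin{equation}\label{phi}
\Phi(\mu)=m^{-j}\sum_{y\in A_1\times\dots\times A_j}\chi(\mu(f_y)),\qquad\mu\in V_j^*.
\end{equation}
There is no uniform decay. For example, $|\Phi(\mu)|=1$ when $\mu$ is evaluation at $\infty$. We therefore estimate the $L^p$ average of $\Phi$ over the frequencies of high rank.

\subsection{Comparison with the classical theory}

Over $\mathbb{C}$, a theorem of Sylvester, in the form given by Comas and Seiguer \cite{cs}, says that the least number of point evaluations needed to represent a functional $\lambda\in V_N^*$ of rank $\rho$ is either $\rho$ or $N+2-\rho$. Corollary \ref{exact} is a finite field analogue, with $N+1=n-k$. The classical argument uses a generic annihilator, whose roots are distinct. Over $\Fq$ the roots must also be rational, and we may need almost all of the $q+1$ available points.

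Note too that a set contained in a proper subfield is not $(j,1)$-splitting for $j\geq2$, since the sum of any of its elements stays in that subfield. Thus no argument using only the size of $A$ can work when $\#A\leq\sqrt q$. The applications require sets well below this size.

\subsection{First observations}

The first lemma is the usual passage from a word to its syndrome.

\begin{lma}\label{syndrome}
Let $R\subseteq\PP$ with $\#R=r>k$, and let $u:R\to\Fq$. There is $\lambda_R\in V_{r-k-1}^*$ such that, for $0\leq e\leq r-k$, a form $Q\in V_e$ annihilates $\lambda_R$ if and only if $Qu=P$ on $R$ for some $P\in V_{k-1+e}$.
\end{lma}

\begin{proof}
The evaluations of $V_{r-2}$ at any $r-1$ points are linearly independent. Hence there are non-zero weights $w_x$ with $\sum_{x\in R}w_xG(x)=0$ for all $G\in V_{r-2}$. By counting dimensions, for $0\leq i\leq r$ the restrictions of $V_{i-1}$ and $V_{r-i-1}$ to $R$ are orthogonal complements for the pairing with these weights. Put
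\[
\lambda_R(F)=\sum_{x\in R}w_xu(x)F(x)
\]
and take $i=k+e$.
\end{proof}

Next we bound the Fourier transform when the roots are uniformly distributed over the whole field.

\begin{lma}\label{bilinear}
Suppose $\nu\in V_e^*$ has rank greater than $a\geq 1$, and let $y$ be uniform in $\Fq^e$. Then
\[
|\EE\,\chi(\nu(f_y))|\leq\sqrt{e!}\;q^{(1-a)/2}.
\]
\end{lma}

\begin{proof}
The hypothesis implies $a\leq e$. Write $f_y=FG$, where $F$ is the product of the first $a$ factors. Then $F\in V_a$ and $\nu_G\in V_a^*$ are independent, and $\nu(f_y)=\nu_G(F)$.

The form $F$ takes each value with probability at most $\alpha=a!\,q^{-a}$. No non-zero element of $V_a$ annihilates $\nu$, so the linear map $V_{e-a}\to V_a^*$ given by $G\mapsto\nu_G$ is surjective. Its fibres have $q^{e-2a}$ elements. Therefore $\nu_G$ takes each value with probability at most
\[
\beta=q^{e-2a}\,(e-a)!\,q^{-(e-a)}=(e-a)!\,q^{-a}.
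\]
By the Cauchy--Schwarz inequality and Plancherel's theorem on $V_a$,
\[
|\EE\,\chi(\nu_G(F))|\leq(q^{a+1}\alpha\beta)^{1/2},
\]
and the result follows since $a!\,(e-a)!\leq e!$.
\end{proof}

\section{Random sets are splitting}\label{randomsec}

Fix $0<\eps\leq1/4$ and define the constants
\[
\eta=\eps/2,\qquad K=\lceil16/\eta\rceil,\qquad M=K(K+13),\qquad p=2M,\qquad\delta=1/p.
\]
For an integer $1\leq c\leq q^\delta$, put
\[
a=12c,\qquad s=Kc,\qquad b=a+s+c,\qquad j=Kb=Mc,\qquad m=\lceil q^\eta\rceil .
\]
Throughout this section $q$ is large in terms of $\eps$, and all estimates are uniform in $c$. In particular,
\begin{equation}\label{sizes}
b\leq j\leq q^{1/M}\leq q^{\eta/16},\qquad j!\leq q^c,\qquad 2^{j+1}\leq q^c,\qquad jm\leq q^\eps .
\end{equation}
Let $y_{i,t}$, for $1\leq i\leq j$ and $1\leq t\leq m$, be independent uniform elements of $\Fq$. Let $A_i=(y_{i,1},\dots,y_{i,m})$, and define $\Phi$ by \eqref{phi}.

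\subsection{Frequencies of high rank}

As in \cite[Theorem 5.1]{fraser}, we bound the expected $L^p$ average through the $p$th moment at a single frequency. Here the summands of $\Phi$ are dependent, and we must keep track of the roots they share.

\begin{thm}\label{lp}
We have
\[
\EE\sum_{\substack{\mu\in V_j^*:\\ \rk\mu>a+s}}|\Phi(\mu)|^p\leq q^{-3cp}.
\]
\end{thm}

\begin{proof}
Fix $\mu$ of rank greater than $a+s$. Let $I$ be a uniformly random $p\times j$ array with entries in $\{1,\dots,m\}$, independent of the $y_{i,t}$. For $1\leq r\leq p$ put $F_r=\prod_{i=1}^j\ell_{y_{i,I(r,i)}}$. Since $p$ is even,
\begin{equation}\label{expand}
\EE|\Phi(\mu)|^p=\EE_I\,\EE_y\prod_{r=1}^p\chi\big((-1)^r\mu(F_r)\big).
\end{equation}
Call an entry of $I$ \emph{repeated} if it equals another entry in the same column. Call a row \emph{heavy} if it has more than $s$ repeated entries, and let $h(I)$ be the number of heavy rows.

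First fix $I$, and condition on the variables indexed by repeated entries. The factors in \eqref{expand} are then independent. If row $r$ is not heavy, then $F_r$ is a fixed non-zero form $g$ of degree at most $s$, multiplied by $j-\deg g$ independent uniform linear factors $\ell_y$. By \eqref{drop}, the functional $\pm\mu_g$ has rank greater than $a$. By Lemma \ref{bilinear} and \eqref{sizes}, the conditional expectation of the $r$th factor has modulus at most
\[
q^{c/2}q^{(1-12c)/2}\leq q^{-5c}.
\]
Bounding the heavy rows trivially, we obtain
\begin{equation}\label{light}
\Big|\EE_y\prod_{r=1}^p\chi\big((-1)^r\mu(F_r)\big)\Big|\leq q^{-5c(p-h(I))}.
\end{equation}

Next we show that heavy rows are rare. If $h(I)=h$, then there are at least $hs$ repeated entries. At least half of these equal an entry higher up in the same column. Given the higher entries, each such coincidence has probability at most $p/m\leq q^{-2\eta/3}$. There are at most $2^{pj}$ possible sets of positions, and $s\geq16c/\eta$, so
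\begin{equation}\label{heavy}
\mathbb{P}(h(I)=h)\leq2^{pj}(p/m)^{hs/2}\leq2^{pj}q^{-5ch}.
\end{equation}
Combining \eqref{expand}, \eqref{light} and \eqref{heavy}, and using \eqref{sizes},
\[
\EE|\Phi(\mu)|^p\leq(p+1)2^{pj}q^{-5cp}\leq q^{-4cp}.
\]
There are $q^{j+1}\leq q^{cp}$ frequencies, which completes the proof.
\end{proof}

Our exponent $p$ is large enough that nothing important is lost in passing from the average to a single frequency; compare \cite[Proposition 2.3]{fraser}.

\begin{cor}\label{high}
With probability $1-o(1)$, every $\lambda\in V_{j+c-1}^*$ of rank greater than $b$ is annihilated by $f_y$ for some $y\in A_1\times\dots\times A_j$.
\end{cor}

\begin{proof}
By Markov's inequality, with probability $1-o(1)$ the sum in Theorem \ref{lp} is less than $q^{-cp}$. Then $|\Phi(\mu)|<q^{-c}$ whenever $\rk\mu>a+s$. By \eqref{drop}, this applies to $\mu=\lambda_g$ for every non-zero $g\in V_{c-1}$. By orthogonality, the proportion of $y$ for which $f_y$ annihilates $\lambda$ is
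\[
q^{-c}\sum_{g\in V_{c-1}}\Phi(\lambda_g)\geq q^{-c}\big(1-(q^c-1)q^{-c}\big)>0,
\]
as required.
\end{proof}

\subsection{Frequencies of low rank}

The remaining functionals have bounded algebraic complexity, and we can use Weil's theorem in the following form \cite[Theorem 2.1]{wan}. If $Q\in\Fq[T]$ has degree $\rho\geq1$ and $\omega$ is a non-trivial character of $(\Fq[T]/(Q))^*$, extended by zero, then
\begin{equation}\label{weil}
\Big|\sum_{y\in\Fq}\omega(T-y)\Big|\leq(\rho-1)\sqrt q.
\end{equation}

\begin{prop}\label{low}
With probability $1-o(1)$, every $\lambda\in V_{j+c-1}^*$ with $c<\rk\lambda\leq b$ is annihilated by $f_y$ for some $y\in A_1\times\dots\times A_j$.
\end{prop}

\begin{proof}
Consider a non-zero $Q\in V_\rho$ with $1\leq\rho\leq b$. Since $\rho<q$, we may fix a linear change of coordinates after which $Q$ does not vanish at infinity. Dehomogenising identifies each $V_i$ with the polynomials in $T$ of degree at most $i$, and $Q$ has degree exactly $\rho$. Put
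\[
\mathcal{A}_Q=\Fq[T]/(Q),\qquad G_Q=\mathcal{A}_Q^*/\Fq^*.
\]
Up to scalars, the forms $\ell_y$ with $y\in\Fq$ become all but one of the polynomials $1$ and $T-x$ with $x\in\Fq$. Hence, by \eqref{weil}, every non-trivial character $\omega$ of $G_Q$ satisfies
\[
\Big|q^{-1}\sum_{y\in\Fq}\omega(\ell_y)\Big|\leq\frac{b\sqrt q+2}{q}\leq\frac{m^{-1/3}}2.
\]
By Hoeffding's inequality, the bound
\begin{equation}\label{mult}
\Big|m^{-1}\sum_{y\in A_i}\omega(\ell_y)\Big|\leq m^{-1/3}
\end{equation}
fails with probability at most $4\exp(-m^{1/3}/16)$. There are $q^{O(b)}$ triples $(i,Q,\omega)$, and $b\log q=o(m^{1/3})$. Thus, with probability $1-o(1)$, \eqref{mult} holds for all these triples. Since $jm\leq q^{1/4}$, we may also assume that the $y_{i,t}$ are distinct.

It follows that every element $z$ of $G_Q$ is represented by some $f_y$. Indeed, the proportion of $y$ which represent it is
\[
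\frac1{\#G_Q}\sum_\omega\overline{\omega(z)}\prod_{i=1}^j\Big(m^{-1}\sum_{y\in A_i}\omega(\ell_y)\Big)\geq\frac{(1-b/m)^j-q^bm^{-j/3}}{\#G_Q}.
\]
Here we used that each $A_i$ contains at most $b$ zeros of $Q$. The right hand side is positive, because $jb=o(m)$ and $m^{j/3}\geq q^{5b}$.

Now suppose $\lambda$ has rank $\rho$ with $c<\rho\leq b$, and let $Q\in V_\rho$ be a non-zero annihilator. Then $\lambda(F)=\Lambda(F\bmod Q)$ for a linear functional $\Lambda$ on $\mathcal{A}_Q$. By the minimality of $\rho$, the functional $\Lambda$ vanishes on no non-zero ideal. So the pairing $\Lambda(FG)$ on $\mathcal{A}_Q$ is non-degenerate. Let $H$ be the orthogonal complement of the polynomials of degree less than $c$. A form in $V_j$ annihilates $\lambda$ exactly when its residue lies in $H$, and so it suffices to find a unit in $H$.

If $\pi$ is an irreducible factor of $Q$, then $(\pi\mathcal{A}_Q)^\perp=(Q/\pi)\mathcal{A}_Q$. This ideal contains the polynomial $T^{\deg\pi-1}Q/\pi$, which has degree $\rho-1\geq c$ and therefore does not lie in $H^\perp$. Hence $H\cap\pi\mathcal{A}_Q$ is a proper subspace of $H$. Fewer than $q$ proper subspaces cannot cover $H$, so $H$ contains a unit.
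\end{proof}

\begin{cor}\label{splitting}
Every $D\subseteq\PP$ with $\#D\geq q-\sqrt q$ contains a $(j,c)$-splitting set of size at most $q^\eps$.
\end{cor}

\begin{proof}
There are $jm\leq q^\eps\leq q^{1/4}$ points $y_{i,t}$. With probability $1-o(1)$ they are distinct and all lie in $D$. By Corollary \ref{high} and Proposition \ref{low}, with probability $1-o(1)$ they then form a $(j,c)$-splitting set.
\end{proof}

\section{Words far from the code}\label{farsec}

A single splitting set in $D$ gives information about every word. We first obtain solutions of \eqref{key} on subsets of $D$, and then show that they fit together.

\begin{prop}\label{glue}
Suppose $j>c\geq1$ and $n=\#D\geq k+c+j$, and that $D$ contains a $(j,c)$-splitting set $A$ with $\#A\leq k$. If $\dist(u)>n-k-c$, then $\rk u\leq c$.
\end{prop}

\begin{proof}
Put $r=k+c+j$, and call $R$ \emph{admissible} if $A\subseteq R\subseteq D$ and $\#R=r$. For such $R$, Lemma \ref{syndrome} gives a functional $\lambda_R\in V_{j+c-1}^*$.

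Suppose $\rk\lambda_R>c$. Then $f_S$ annihilates $\lambda_R$ for some $S\subseteq A$ of size $j$. So $f_Su=P$ on $R$ for some $P\in V_{k-1+j}$. The form $P$ vanishes on $S$, and hence $P=f_SP'$ with $P'\in V_{k-1}$. Thus $u$ agrees with the codeword $P'$ at the $k+c$ points of $R\setminus S$, contrary to our assumption. Therefore $\rk\lambda_R\leq c$, and
\[
Q_Ru=P_R\ \text{ on }R\qquad\text{for some }0\neq Q_R\in V_c\text{ and }P_R\in V_{k-1+c}.
\]

If two admissible sets $R,R'$ share $r-1$ points, then $Q_{R'}P_R-Q_RP_{R'}$ vanishes at those points. It has degree $k-1+2c<r-1$, so it is zero. Any two admissible sets are connected by exchanging one point at a time. Hence the fraction $P_R/Q_R$ does not depend on $R$. Write it in lowest terms as $P_0/Q_0$, with $Q_0\in V_e$ and $P_0\in V_{k-1+e}$, taking $Q_0=1$ if the fraction is zero. Then $Q_R=G_RQ_0$ and $P_R=G_RP_0$ for some non-zero $G_R\in V_{c-e}$.

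Let
\[
E=\{x\in D:Q_0(x)u(x)\neq P_0(x)\}.
\]
The form $G_R$ vanishes on $E\cap R$, so $\#(E\cap R)\leq c-e$ for every admissible $R$. Since $r-\#A>c$, every subset of $D$ with at most $c+1$ points lies in an admissible set. Therefore $\#E\leq c-e$. Finally, $f_EQ_0u=f_EP_0$ on all of $D$, and $f_EQ_0$ has degree at most $c$.
\end{proof}

We can now prove the structure theorem.

\begin{thm}\label{main}
For every $\eps>0$ there are $\delta,L>0$ such that the following holds for all sufficiently large $q$. Let $D\subseteq\PP$ with $n=\#D\geq q-\sqrt q$, let $k\geq q^\eps$, and let $c$ be an integer with
\[
1\leq c\leq\min\{q^\delta,(n-k)/L\}.
\]
Then every word of rank greater than $c$ satisfies $\dist(u)\leq n-k-c$.
\end{thm}

\begin{proof}
We may assume $\eps\leq1/4$. Take $\delta$, $M$ and $j=Mc$ as in Section \ref{randomsec}, and put $L=M+1$. Then $n\geq k+c+j$, and the result follows from Corollary \ref{splitting} and Proposition \ref{glue}.
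\end{proof}

For the words not covered by Theorem \ref{main}, we obtain the distance exactly.

\begin{cor}\label{exact}
Under the hypotheses of Theorem \ref{main}, suppose $u$ has rank $\rho$ with $1\leq\rho\leq c$, and let $Q$ be as in \eqref{key}. Then
\[
\dist(u)=\begin{cases}\rho&\text{if $Q$ has $\rho$ distinct zeros in $D$,}\\ n-k+1-\rho&\text{otherwise.}\end{cases}
\]
\end{cor}

\begin{proof}
In the first case $P$ vanishes at the zeros of $Q$, so $Q$ divides $P$. Then $u$ agrees with the codeword $P/Q$ away from these zeros, and \eqref{rankdist} gives $\dist(u)=\rho$.

In the second case, suppose $u$ agrees with some $P'\in V_{k-1}$ at $k+\rho$ points. Then $QP'-P$ has more zeros than its degree, so it is zero. Thus $u=P'$ away from the zeros of $Q$, giving $\dist(u)<\rho$ and contradicting \eqref{rankdist}. Hence $\dist(u)\geq n-k+1-\rho$. The reverse inequality is trivial for $\rho=1$. For $\rho\geq2$ it is Theorem \ref{main} with $\rho-1$ in place of $c$.
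\end{proof}

Some assumption on $D$ is needed. If $D$ is a proper additive subgroup of $\Fq$ and $\beta\notin D$, then $x^{k+1}-\beta x^k$ cannot agree with a codeword at $k+1$ points, since these points would sum to $\beta$. Some assumption on $k$ is also needed, since every permutation of $\Fq$ is a deep hole of $C_1(\Fq)$.

\section{Arcs and deep holes}\label{applications}

An \emph{arc} in $\PG(N,q)$ is a set of at least $N+1$ points, any $N+1$ of which are linearly independent. It is \emph{complete} if it lies in no larger arc. A \emph{normal rational curve} is a projective image of the $q+1$ evaluation functionals in $V_N^*$.

We use two classical results at the ends of the range of $k$. The first is due to Segre and Thas \cite{thas} for odd $q$, and to Bruen--Thas--Blokhuis \cite{btb} and Storme--Thas \cite{st} for even $q$; see the survey \cite{hs}. It is known for $k$ up to a constant multiple of $\sqrt q$, but we need less.

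\begin{thm}\label{smallk}
Let $q$ be sufficiently large and $2\leq k\leq q^{1/4}$.
\begin{enumerate}
\item If $q$ is odd or $k\geq3$, then every arc in $\PG(k,q)$ has at most $q+1$ points.
\item If $q$ is odd or $k\geq4$, then every arc in $\PG(k,q)$ with $q+1$ points is a normal rational curve.
\end{enumerate}
\end{thm}

This is relevant because, if $\dist(u)=n-k$, then the $n+1$ points
\begin{equation}\label{arc}
(0,\dots,0,1)\qquad\text{and}\qquad\big(X^0Z^{k-1}(x),\dots,X^{k-1}Z^0(x),u(x)\big),\quad x\in D,
\end{equation}
form an arc in $\PG(k,q)$. Indeed, a dependence among $k+1$ of them would make $u$ agree with a codeword at $k+1$ points.

The second result is a theorem of Seroussi and Roth \cite{sr}. See Kaipa \cite{kaipa} for its formulation in terms of deep holes.

\begin{thm}\label{largek}
Suppose $\lfloor(q-1)/2\rfloor\leq k\leq n-2$, and that $n-k\neq3$ if $q$ is even. If $\dist(u)=n-k$, then \eqref{key} holds with $Q=\ell_x$ for some $x\in\PP\setminus D$.
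\end{thm}

Our results fill the range between these two theorems.

\begin{cor}\label{middle}
For $q$ sufficiently large and $D\in\{\Fq,\PP\}$, the conclusion of Theorem \ref{largek} holds whenever $q^{1/4}\leq k\leq n-2$, with $n-k\neq3$ if $q$ is even.
\end{cor}

\begin{proof}
Take $\eps=1/4$ and $c=1$ in Theorem \ref{main}. If $n-k\geq L$, then $u$ has rank one. Since $\dist(u)>1$, Corollary \ref{exact} shows that the zero of $Q$ is not in $D$. If $n-k<L$, then Theorem \ref{largek} applies.
\end{proof}

\subsection{Normal rational curves}

Seroussi and Roth \cite{sr} proved completeness for $N$ up to about $q/2$, outside the plane in characteristic two. Storme \cite{storme} reached $N\leq q-C\sqrt{q\log q}$, and the constant was improved in \cite{bdmp}. The theory of large arcs covers $N\geq q-C'\sqrt q$, and Ball's theorem \cite{ball} covers prime $q$. A subset of a conic with $o(\sqrt q)$ points has too few secants to cover the plane, so projection onto a conic cannot give a comfortable overlap between these ranges. We obtain the full statement for large $q$.

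\begin{thm}\label{nrc}
Let $q$ be sufficiently large. Suppose that $2\leq N\leq q-2$ if $q$ is odd, and that $3\leq N\leq q-3$ if $q$ is even. Then every normal rational curve in $\PG(N,q)$ is a complete arc. Moreover, for $k=q-N$ the code $C_k(\PP)$ has covering radius $q-k$.
\end{thm}

\begin{proof}
Let $D=\PP$, so that $n-k=N+1$. We claim that no word has $\dist(u)=N+1$. For $k\geq q^{1/4}$ this follows from Corollary \ref{middle}, since $\PP\setminus D$ is empty. For smaller $k$, such a word would give an arc \eqref{arc} with $q+2$ points, contradicting Theorem \ref{smallk}.

The map $u\mapsto\lambda_D$ from Lemma \ref{syndrome} is linear, has kernel $C_k(D)$, and is onto $V_N^*$. It sends a word supported at a single point $x$ to a non-zero multiple of evaluation at $x$. By the claim, every element of $V_N^*$ therefore lies in the span of $N$ points of the curve. So no point can be added to the arc.

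The claim also shows that the covering radius is at most $q-k$. For the lower bound take $u=P/Q$, where $Q\in V_2$ is irreducible and does not divide $P\in V_{k+1}$. For each $P'\in V_{k-1}$ the form $QP'-P$ is non-zero, so $u$ agrees with $P'$ at no more than $k+1$ points.
\end{proof}

The excluded cases are genuine exceptions. For even $q$ a conic extends to a hyperoval, and by duality the curve in $\PG(q-2,q)$ also extends. The link between completeness and the covering radius is due to D\"ur \cite{dur}.

\subsection{The Cheng--Murray conjecture}

A polynomial of degree exactly $k$ agrees with each codeword of $C_k(\Fq)$ at no more than $k$ points. So this code has covering radius $q-k$, and all such polynomials are deep holes. Cheng and Murray \cite{cm} conjectured the converse, which we state for odd $q$.

\begin{conj}\label{cmconj}
If $q$ is odd and $2\leq k\leq q-2$, then every deep hole of $C_k(\Fq)$ is given by a polynomial of degree $k$.
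\end{conj}

Weil's theorem excludes further deep holes of degree only slightly larger than $k$, see \cite{liwan}. The conjecture was proved for $k$ less than the characteristic by Zhuang, Cheng and Li \cite{zcl}, and for $k\geq\lfloor(q-1)/2\rfloor$ by Kaipa \cite{kaipa}.

\begin{thm}\label{cmthm}
Conjecture \ref{cmconj} holds for all sufficiently large odd $q$. Its conclusion also holds for all sufficiently large even $q$, provided $4\leq k\leq q-2$ and $k\neq q-3$.
\end{thm}

\begin{proof}
Let $u$ be a deep hole. It is not a codeword, so it suffices to show that it is a polynomial of degree at most $k$. For $k\geq q^{1/4}$, Corollary \ref{middle} gives $Zu=P$ on $\Fq$ with $P\in V_k$, as required.

For $k<q^{1/4}$, the arc \eqref{arc} is a normal rational curve by Theorem \ref{smallk}. Parametrise it so that $(0,\dots,0,1)$ corresponds to $\infty$. This gives linearly independent polynomials $g_0,\dots,g_k$ of degree at most $k$, with $\deg g_i\leq k-1$ for $i<k$, and a permutation $t\mapsto x(t)$ of $\Fq$, such that
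\[
g_0(t)\neq0,\qquad g_i(t)=x(t)^ig_0(t)\quad(i<k),\qquad g_k(t)=u(x(t))g_0(t)
\]
for all $t\in\Fq$. For $i\leq k-3$ the identity $g_ig_{i+2}=g_{i+1}^2$ holds on $\Fq$. It has degree less than $q$, so it holds as an identity of polynomials.

Write $g_1/g_0=\alpha/\beta$ in lowest terms, noting that this fraction is not constant. Then $g_0=\gamma\beta^{k-1}$ and $g_{k-1}=\gamma\alpha^{k-1}$ for a polynomial $\gamma$. The degree bounds force $\gamma$ to be constant and $\alpha,\beta$ to have degree at most one. Since $g_0$ has no zeros in $\Fq$, the polynomial $\beta$ is constant. Hence $g_0$ is constant, $x(t)$ is affine in $t$, and $u$ is a polynomial of degree at most $k$.
\end{proof}

\subsection{Deep holes of projective codes}

By Theorem \ref{nrc}, the deep holes of a projective code lie one step closer to the code than those of a standard code. Zhang, Wan and Kaipa \cite{zwk} constructed families of them, and proved a classification for redundancy at most four. The case $c=2$ of our structure theorem gives a classification for nearly all dimensions.

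\begin{thm}\label{prs}
For every $\eps>0$ there is $L'$ such that, if $q$ is sufficiently large and $q^\eps\leq k\leq q-L'$, then the deep holes of $C_k(\PP)$ are exactly the following words:
\begin{enumerate}
\item $u=P/Q$, where $Q\in V_2$ is irreducible and does not divide $P\in V_{k+1}$;
\item $u=P/\ell_x$ on $\PP\setminus\{x\}$ with $u(x)$ arbitrary, where $P\in V_k$ and $P(x)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $L'=2L+3$, with $L$ as in Theorem \ref{main}, and apply that theorem and Corollary \ref{exact} with $c=2$. Words of rank greater than two have distance at most $q-k-1$. Words of rank at most one have distance at most one. A word of rank two has distance $2$ if $Q$ has two distinct zeros in $\PP$, and distance $q-k$ otherwise.

Thus the deep holes are the words of rank two for which $Q$ is irreducible or a multiple of some $\ell_x^2$. In the latter case \eqref{key} shows that $\ell_x$ divides its right hand side. So every deep hole has one of the two stated forms, the non-divisibility conditions being forced by $\dist(u)>1$. Conversely, each listed word satisfies \eqref{key} with such a $Q$. It agrees with any codeword at no more than $k+1$ points, and so is a deep hole.
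\end{proof}

We do not know whether this classification persists for dimensions as small as $\log q$.

\end{document}
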